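\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\newcommand*{\Zb}{\mathbb Z}
\newcommand*{\Pv}{{\bf P}}
\newcommand*{\Ev}{{\bf E}}
\newcommand*{\Gc}{\mathcal G}
\newcommand*{\Bc}{\mathcal B}
\newcommand*{\ve}{\varepsilon}
\newcommand*{\te}{\theta}
\newcommand*{\ka}{\kappa}
\newcommand*{\gap}{\mathrm{gap}_N}
\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{lm}[tm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Mixing of the open asymmetric exclusion process\\ away from the maximal current phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{BKS} bound current fluctuations by keeping the labels of second class particles in order, up to geometric errors. We show that this \emph{microscopic concavity} survives contact with arbitrary reservoirs, and apply it to the open asymmetric simple exclusion process on $N$ sites. In the high and low density phases we prove cutoff, with a window of order $\sqrt N$ and an explicit Gaussian profile. On the coexistence line we find the exact asymptotics of the spectral gap, and show that mixing takes time of order $N^2$, without cutoff. The results hold for all values of the rates in these phases. They settle conjectures of Gantert, Nestoridi and Schmid and confirm a prediction of de Gier and Essler.
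\end{abstract}

\section{Introduction}

The open asymmetric simple exclusion process (ASEP) is conjectured to exhibit cutoff in its high and low density phases, and to mix in time of order $N^2$ on the line that separates them. These conjectures are due to Gantert, Nestoridi and Schmid \cite{GNS}, who proved that the mixing time has order $N$ inside the two phases. Elboim and Schmid \cite{ES} proved both conjectures for the totally asymmetric process. They used last passage percolation, which is not available once particles can jump backwards. We prove the conjectures in general. We also obtain the cutoff window, the cutoff profile, and the constant in the spectral gap on the coexistence line. To our knowledge these three are new even in the totally asymmetric case.

The proof rests on four properties of the height function:
\begin{enumerate}
\item the maximum of two evolutions with ordered densities is again an evolution, up to a geometric error, whatever happens at the ends of the interval;\label{it:max}
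\item all initial states have merged once the inflow on the left has been visibly slowed by the reservoir on the right;\label{it:merge}
\item a lower bound on the height along straight space-time lines;\label{it:line}
\item a lower bound on the height at a reservoir, in terms of independent Gaussian contributions.\label{it:res}
\end{enumerate}
Properties \ref{it:max} and \ref{it:merge} are our form of microscopic concavity.

Here is the argument in outline. In the high density phase, start from the empty configuration. Particles cross the interval and pile up at the right end, and a shock then travels back. The height at the left end is the larger of two terms, one produced by each reservoir. Properties \ref{it:max}, \ref{it:line} and \ref{it:res} determine both terms to within $o(\sqrt N)$. While the left term is larger, the shock is still inside and the process is far from stationary. As soon as the right term is larger, property \ref{it:merge} couples everything. On the coexistence line the difference of the two terms has no drift and becomes a Brownian motion, whose exit time from an interval gives the gap.

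The central idea is taken from \cite{BKS} and its companion \cite{BKS1}. There one conditions on two ordered processes, follows a tagged label among the second class particles between them, and checks that each update preserves a geometric bound. We do the same with an interface in the space of labels. Control of labels by a blocking measure goes back to Ferrari, Kipnis and Saada \cite{FKS}, and related arguments appear in \cite{BS,GNS}. Aggarwal, Corwin and Hegde \cite{ACH} used it to show that ASEP on $\Zb$ nearly commutes with maxima; property \ref{it:max} is a version of that fact for intervals. Our computation uses G\"artner's exponential transform \cite{Ga}. The way we extract Gaussian terms from stationary currents follows Ferrari and Fontes \cite{FF}.

For the closed segment, cutoff is due to Labb\'e and Lacoin \cite{LL} and its profile to Bufetov and Nejjar \cite{BN}. He and Schmid \cite{HS} found the profile with one open end. The random walk picture of the shock on the coexistence line is the domain wall theory of \cite{KSKS}. The value of the gap was computed by Bethe ansatz in \cite{dGE}, and the stationary location of the shock is studied in \cite{SY}.

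We do not treat the maximal current phase, for which see \cite{Sch,FS}. Nearest neighbor jumps are essential, since they keep the labels ordered. The only input from exact formulas is a one-point tail bound on $\Zb$ from \cite{ACG}. In particular we use no formula for the stationary law and no relation between the boundary rates.

Section \ref{sc:model} gives the model, the results and the statement of microscopic concavity, which is proved in Section \ref{sc:mc}. Section \ref{sc:lb} establishes properties \ref{it:line} and \ref{it:res}. Sections \ref{sc:cut} and \ref{sc:co} prove the two theorems. A concentration estimate is left to the Appendix.

\section{The model, properties and results}\label{sc:model}

\subsection{The model}

Fix $p>q\ge0$ with $p+q=1$, and put $\ka=p-q$ and $\tau=p/q$. Fix also $\alpha,\beta>0$ and $\gamma,\delta\ge0$. Configurations are $\eta\in\{0,1\}^{\{1,\dots,N\}}$. Subject to exclusion, particles jump right at rate $p$ and left at rate $q$. At site $1$ they enter at rate $\alpha$ and leave at rate $\gamma$. At site $N$ they leave at rate $\beta$ and enter at rate $\delta$. We call $\alpha$ the \emph{entry rate} and $\beta$ the \emph{exit rate}.

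Let $\mu_N$ be the stationary law, and set
\[
d_N(t)=\max_\eta\|\Pv_\eta(\eta_t\in\cdot)-\mu_N\|_{\rm TV},\qquad t_N(\ve)=\inf\{t:d_N(t)\le\ve\}.
\]
Let $\gap$ be the least real part of a nonzero eigenvalue of minus the generator. As for any finite irreducible chain,
\begin{equation}\label{eq:gap}
\gap=-\lim_{t\to\infty}t^{-1}\log d_N(t),\qquad d_N(t)\ge\tfrac12e^{-\gap t}.
\end{equation}

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-n})$ for every $n$. Polynomially many such events can be intersected. We write $\ell=2\lceil\log^2N\rceil$, and $o_P(\sqrt N)$ for a variable that tends to zero in probability after division by $\sqrt N$. Constants $C$ do not depend on $N$. Spatial points are rounded to integers.

\subsection{The basic coupling}

A \emph{profile} is an integer function $h$ on an interval of $\Zb$ with increments $\pm1$. It encodes particles through $h(x)-h(x-1)=2\eta_x-1$. Every site of $\Zb$ has a rate one Poisson clock. Each ring has an independent mark, \emph{down} with probability $p$ and \emph{up} with probability $q$. A ring at $x$ sets $h(x)$ to
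\begin{equation}\label{eq:rule}
\max\{h(x-1),h(x+1)\}-1\ \text{ (down)},\qquad\min\{h(x-1),h(x+1)\}+1\ \text{ (up)}.
\end{equation}
A \emph{solution} on $[z,z']$ is a path of profiles whose interior sites move by \eqref{eq:rule} and in no other way. Its two end values may move arbitrarily.

The open ASEP is the solution on $[0,N]$ in which $h(0)$ is set to $h(1)-1$ at rate $\alpha$ and to $h(1)+1$ at rate $\gamma$, while $h(N)$ is set to $h(N-1)-1$ at rate $\beta$ and to $h(N-1)+1$ at rate $\delta$. With $\alpha,\beta$ replaced by $\alpha',\beta'$ we speak of an \emph{$(\alpha',\beta')$-process}. All processes share their clocks, and a boundary clock of larger rate contains the rings of one of smaller rate. The reflection $x\mapsto N-x$ of profiles exchanges the two reservoirs.

We say that $f$ is \emph{denser} than $g$ if $f-g$ is nondecreasing in space. Two standard orderings will be used freely.
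\begin{itemize}
\item An inequality $k\le h$ between solutions persists as long as it holds at both ends. It does hold at an end if $k$ is kept there one below its neighboring value. It also holds there if both are attached to that reservoir and $k$ has the larger or equal entry (respectively exit) rate. In particular, the supremum distance between two $(\alpha',\beta')$-processes does not increase.
\item $f$ stays denser than $g$ if its entry rate is at least, and its exit rate at most, that of $g$. The same is true if, in place of a left reservoir, the first site of $f$ is kept occupied.
\end{itemize}
Let $P_N(t)$ be the probability that the open processes started empty and full have different configurations at time $t$. By the second ordering,
\begin{equation}\label{eq:PN}
d_N(t)\le P_N(t),\qquad P_N(t+t')\le P_N(t)P_N(t').
\end{equation}

\subsection{Hydrodynamics and stationary solutions}

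For a slope $\te\in(-1,1)$ define
\[
\alpha_\te=\ka\frac{1+\te}2+\gamma\frac{1+\te}{1-\te},\qquad\beta_\te=\ka\frac{1-\te}2+\delta\frac{1-\te}{1+\te},\qquad v(\te)=\frac\ka2(1-\te^2).
\]
The rate $\alpha_\te$ increases with $\te$, and $\beta_\te$ decreases. The Bernoulli law $\nu$ of density $\varrho=(1+\te)/2$ is stationary for the $(\alpha_\te,\beta_\te)$-process. Indeed, the bulk contributes $\ka(\eta_N-\eta_1)$ to the relative rate of change of $\nu(\eta)$, and the reservoirs contribute $\ka(\eta_1-\varrho)$ and $\ka(\varrho-\eta_N)$.

Let $S^\te$ be this stationary process, with $S^\te_0(0)=0$. We couple the initial states so that $S^\te$ gets denser as $\te$ grows. Its mean is $\Ev S^\te_t(x)=\te x-v(\te)t$. The Appendix shows the following, uniformly for $\te$ in compact sets. W.o.p., for all $x,y$ and all $s,t\le N^3$ with $|t-s|$ at most a fixed multiple of $N$,
\begin{equation}\label{eq:conc}
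\bigl|S^\te_t(y)-S^\te_s(x)-\te(y-x)+v(\te)(t-s)\bigr|\le C\ell\sqrt{1+|y-x|+|t-s|}.
\end{equation}

Define $u\in[0,1)$ by $\alpha_{-u}=\min\{\alpha,\alpha_0\}$, and $w\in[0,1)$ by $\beta_w=\min\{\beta,\beta_0\}$. The \emph{high density phase} is $w>u$, the \emph{low density phase} is $u>w$, and the \emph{coexistence line} is $u=w>0$. We abbreviate
\[
L=S^{-u},\qquad R=S^w.
\]
If $u>0$, then $L$ has the true left reservoir. If $w>0$, then $R$ has the true right one.

Let $G^{x,s}$ be the solution on $\Zb$ started at time $s$ from $-|\cdot-x|$. It always stays below its initial profile. Put
\[
\Gamma(x,t)=-\frac{\ka t}2-\frac{x^2}{2\ka t},\qquad\text{so that}\quad\Gamma(x,t)=\te x-v(\te)t\ \text{ when }x=-\ka\te t.
\]
We use the following estimate of Aggarwal, Corwin and Ghosal \cite[Section 3 and Appendix B]{ACG}. For every $\ve>0$ there is $c>0$ such that, for $t>1$, $|x|\le(1-\ve)\ka t$ and $0\le a\le t$,
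\[
\Pv\bigl\{|G^{0,0}_t(x)-\Gamma(x,t)|\ge at^{1/3}\bigr\}\le c^{-1}te^{-ca}.
\]
Take a union bound over integer times, and note that w.o.p.\ no relevant clock rings $\ell$ times in a unit interval. For given $x$ and $s$ this gives, w.o.p.,
\begin{equation}\label{eq:step}
|G^{x,s}_{s+r}(y)-\Gamma(y-x,r)|\le N^{0.34}\quad\text{whenever }0<r\le N,\ |y-x|\le(1-\ve)\ka r.
\end{equation}

\subsection{Results}

Let $\Phi$ be the standard normal distribution function.

\begin{tm}\label{tm:cut}
In the high density phase, set
\[
T_N=\frac{4w}{\ka(w^2-u^2)}\,N,\qquad
\sigma=\frac2{\ka(w^2-u^2)}\sqrt{\frac{4w[w(1-w^2)+u(1-u^2)]}{w^2-u^2}-2(1-w^2)}.
\]
Then for every real $a$,
\[
\lim_{N\to\infty}d_N\bigl(T_N+a\sigma\sqrt N\bigr)=1-\Phi(a).
\]
In the low density phase the same holds with $u$ and $w$ exchanged.
\end{tm}

\begin{cor}[Cutoff]
In the high and low density phases, for every $\ve\in(0,1)$,
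\[
t_N(\ve)=T_N+\sigma\Phi^{-1}(1-\ve)\sqrt N+o(\sqrt N).
\]
\end{cor}

\begin{tm}\label{tm:gap}
On the coexistence line,
\[
\lim_{N\to\infty}N^2\gap=\lambda:=\frac{\pi^2\ka(1-w^2)}{4w}.
\]
Moreover, $\limsup_NP_N(tN^2)\le e^{-\lambda t+o(t)}$ as $t\to\infty$.
\end{tm}

Together with \eqref{eq:gap} and \eqref{eq:PN} this gives the following.

\begin{cor}[No cutoff]
On the coexistence line, $t_N(\ve)$ has order $N^2$ for each $\ve<1/2$. Both the lower and the upper limit of $t_N(\ve)/N^2$ are asymptotic to $\lambda^{-1}\log(1/\ve)$ as $\ve\to0$.
\end{cor}

\subsection{Microscopic concavity}

An \emph{ordered pair} consists of two solutions $f,g$ on $[z,z']$, run from a time $s$, such that $f-g$ is even and $f$ is denser than $g$ at all times. Each of them will be an open process, a process on $\Zb$, or a process whose first site is kept occupied, possibly restricted to $[z,z']$. Constants added to $f$ or $g$ are rounded so that $f-g$ stays even. The jumps of $f-g$ are the second class particles, and its values serve as their labels.

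Call a ring at an interior site $x$ \emph{hidden} if $f-g$ increases by $4$ from $x-1$ to $x+1$. Then $f$ rises and $g$ falls through $x$, so neither moves, whatever the mark. We may give each ring two independent marks, and use the second one exactly at the hidden rings. This does not change the law of the marks in use. Let $\Gc$ be generated by the past up to time $s$, all ring times, the boundary clocks and the first marks. Then $f$, $g$ and the set of hidden rings are $\Gc$-measurable, while the hidden marks are i.i.d.\ and independent of $\Gc$.

\begin{pr}\label{pr:mc}
For an ordered pair there are random functions $F_t:2\Zb\to2\Zb$, $t\ge s$, with the following properties.
\begin{itemize}
\item $F_s(j)=j^+$, $F_t(j)\ge j^+$, and $F_t(j+2)-F_t(j)\in\{0,2\}$.
\item $m_t=g_t+F_t(f_t-g_t)$ is a solution.
\item Given $\Gc$, $F_t$ is nondecreasing in the hidden marks (with up above down), and
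\begin{equation}\label{eq:geom}
\Pv\{F_t(j)\ne j^+\mid\Gc\}\le\frac{\tau^{-|j|/2}}{\tau-1}.
\end{equation}
For $q=0$ the right side is read as zero.
\end{itemize}
\end{pr}

Thus $m$ starts from $f\vee g$ and stays close to it. We mostly use this through a comparison principle.

\begin{cor}\label{cr:comp}
Take an ordered pair on $[z,z']\subseteq[0,N]$. W.o.p.\ the following holds for all $t\le N^3$, simultaneously for all pairs $(f,g)$ obtained by adding constants of size at most $N^4$ to its members. Let $k$ be a solution with $k_s\le f_s\vee g_s$. Suppose that during $[s,t]$,
\begin{itemize}
\item either $k(z)\le g(z)$ throughout; or $g(z)\ge f(z)+\ell$ throughout, and $k$ and $g$ are attached to the left reservoir, the entry rate of $k$ being at least that of $g$;
\item either $k(z')\le f(z')$ throughout; or $f(z')\ge g(z')+\ell$ throughout, and $k$ and $f$ are attached to the right reservoir with the same exit rate.
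\end{itemize}
Then $k\le(f\vee g)+\ell$ on $[z,z']$ during $[s,t]$.
\end{cor}

The next statement turns an inequality between heights into exact merging.

\begin{pr}\label{pr:merge}
Let $h$ be the open process started from the empty profile $h_0(x)=-x$. Let $g$ be an $(\alpha',\beta')$-process with $g_0=h_0$, where $\alpha'\le\alpha$ and $\beta'\ge\beta$. Then for all $t$ and $n\ge1$,
\[
\Pv\{\text{the empty and full starts differ at time }t,\ h_t(0)-g_t(0)\ge2n\}\le\frac{\tau^{-n}}{1-\tau^{-1}}.
\]
\end{pr}

\section{Proof of microscopic concavity}\label{sc:mc}

We begin with two remarks on a ring at $x$. Let $m$ be denser than $g$, and $f$ denser than $m$. Then
\[
g(x+1)-g(x-1)\le m(x+1)-m(x-1)\le f(x+1)-f(x-1),
\]
and these numbers lie in $\{-2,0,2\}$. If the ring is not hidden, then the first is nonnegative or the last is nonpositive. Hence:
\begin{equation}\label{eq:copy}
\parbox{0.82\textwidth}{at a ring that is not hidden, the new values of $f,m,g$ at $x$ are their values at one common neighbor, plus one common number $\pm1$; the neighbor is $\Gc$-measurable.}
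\end{equation}
Next, for $q>0$ write $Z^m=\tau^{m/2}$. Averaging \eqref{eq:rule} over the mark gives
\begin{equation}\label{eq:lin}
\Ev Z^m_{\rm new}(x)=\sqrt{pq}\,\bigl(Z^m(x-1)+Z^m(x+1)\bigr).
\end{equation}
At a hidden ring $f$ and $g$ do not move, so $Z^f$ and $Z^g$ satisfy \eqref{eq:lin} without the expectation.

\begin{proof}[Proof of Proposition \ref{pr:mc}]
We change $F$ only at hidden rings. The condition on its increments makes $m$ a profile that lies between $g$ and $f$ in density. By \eqref{eq:copy}, $m$ follows \eqref{eq:rule} at every ring that is not hidden. A move of $f$ or $g$ at an end changes $m$ only at that end.

At a hidden ring at $x$, the label $j=f(x)-g(x)$ occurs at no other site. We update $m(x)$ by \eqref{eq:rule} and redefine $F(j)=m(x)-g(x)$. Since $m$ remains a profile, the increments of $F$ remain in $\{0,2\}$. The rule \eqref{eq:rule} is monotone in the profile and in the mark. This gives the monotonicity of $F$, and it preserves $m(x)\ge f(x)\vee g(x)$, that is, $F(j)\ge j^+$. If $q=0$, the rule commutes with maxima and $F(j)=j^+$ for ever.

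For $q>0$ put $\phi(j)=\Ev[\tau^{F(j)/2}\mid\Gc]$. At a hidden ring $g(x\pm1)=g(x)\mp1$. So by \eqref{eq:lin} the ring replaces $\phi(j)$ by
\[
p\,\phi(j-2)+q\,\phi(j+2).
\]
This operation fixes $1+\tau^{j/2}$, which bounds $\phi$ initially. The bound therefore holds at all times, and
\[
\Ev\bigl[\tau^{(F(j)-j^+)/2}-1\bigm|\Gc\bigr]\le\tau^{-|j|/2}.
\]
The variable inside is nonnegative, and is at least $\tau-1$ when $F(j)\ne j^+$. This proves \eqref{eq:geom}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:comp}]
Apply \eqref{eq:geom} after each ring, for each of the polynomially many differences of the added constants. W.o.p.\ $F(j)=j^+$ for $j=\pm(\ell-2)$ at all times. The restriction on the increments of $F$ then gives
\begin{equation}\label{eq:m}
f\vee g\le m\le(f\vee g)+\ell,\qquad m=f\vee g\ \text{ wherever }|f-g|\ge\ell-2.
\end{equation}
It remains to check that $k\le m$ persists at the ends. Under the first alternative at $z$ this is clear. Under the second, $m=g$ at $z$ and $z+1$. So $m$ obeys the boundary rule of $g$, and $k$ differs from this rule only by extra downward moves. The end $z'$ is treated in the same way.
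\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:merge}]
Assume $q>0$; the case $q=0$ follows by letting $q\downarrow0$ with $N$, $t$ and the boundary rates fixed. Let $f$ be the open process started from the full profile $f_0(x)=x$. Then $(f,g)$ is an ordered pair and $h$ lies between them in density. Define
\[
\tilde f=f+h(N)-f(N),\qquad\Psi(x)=\frac{Z^h(x)-Z^{\tilde f}(x)}{Z^g(x)}.
\]
Since $h-f$ is nonincreasing, $\Psi\ge0$. Also $\Psi(N)=0$ always, and $\Psi\le1$ initially. We check that each step preserves $\max_x\Ev[\Psi(x)\mid\Gc]\le1$.
\begin{itemize}
\item At a ring that is not hidden, $\Psi(x)$ is copied from a $\Gc$-measurable neighbor, by \eqref{eq:copy}.
\item At a hidden ring, \eqref{eq:lin} shows that the conditional mean of the new $\Psi(x)$ is an average of $\Psi(x\pm1)$. The weights $\sqrt{pq}\,Z^g(x\pm1)/Z^g(x)$ are $\Gc$-measurable and sum to one.
\item A left boundary ring common to all three processes sets $\Psi(0)=\Psi(1)$. An entry ring for $f$ and $h$ alone gives $\Psi(0)\le\Psi(1)$, because $g(0)\ge g(1)-1$.
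\item A right boundary ring for $f$ and $h$ replaces $h(N)-f(N)$ by $h(N-1)-f(N-1)$, which is no smaller. So $\Psi(x)$ does not increase for $x<N$. A move of $g(N)$ leaves $\Psi$ unchanged.
\end{itemize}
Hence $\Ev\Psi_t(0)\le1$. If the configurations of $f$ and $h$ differ, then $\tilde f(0)\le h(0)-2$. On the event in the statement we thus have $\Psi_t(0)\ge(1-\tau^{-1})\tau^n$, and Markov's inequality applies.
\end{proof}

\section{Lower bounds for the height}\label{sc:lb}

We first transfer \eqref{eq:step} to the interval, for a line that keeps clear of the ends.

\begin{lm}\label{lm:leg}
Fix $\ve\in(0,1)$. Let $T\le N/20$ and $0\le z<x,y\le3N/4$. Suppose that $x'=x-z$ and $y'=y-z$ satisfy
\[
x',y'\le(1-\ve)\ka T,\qquad x'y'\ge N^{0.35}T.
\]
Then w.o.p.\ every solution $h$ on $[0,N]$ has $h_{s+T}(y)-h_s(x)\ge\Gamma(y-x,T)-N^{0.35}$.
\end{lm}

\begin{proof}
Put $K=N^{0.34}$. Let $f$ evolve on $[z,\infty)$ from $-|\cdot-x|$ at time $s$, with site $z+1$ kept occupied. Let
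\[
k=G^{x,s},\qquad g=G^{z,s}-\frac{x'^2}{2\ka T}+3K.
\]
Then $(f,g)$ is an ordered pair on $[z,N]$, and $k_s=f_s$. The front of moved sites advances to the right no faster than a rate one Poisson process. So w.o.p.\ neither $f$ nor $k$ moves at $N-1$ or $N$ before time $s+T$. On this event $k(N)=f(N)$, and $h-h_s(x)\ge f$ for every solution $h$.

We claim that for $r\le T$,
\[
k_{s+r}(z)\le-\frac{\ka r}2-\frac{x'^2}{2\ka T}+K\le g_{s+r}(z).
\]
The second inequality is \eqref{eq:step}. So is the first when $x'\le(1-\ve/2)\ka r$. Otherwise use $k_{s+r}(z)\le-x'$ together with
\[
\frac{\ka r}2+\frac{x'^2}{2\ka T}\le\frac{x'}2\Bigl(\frac1{1-\ve/2}+1-\ve\Bigr)\le x'.
\]
Corollary \ref{cr:comp} now gives $k\le(f\vee g)+\ell$. At the point $y$ and time $s+T$, \eqref{eq:step} yields
\[
k\ge\Gamma(y-x,T)-K,\qquad g\le\Gamma(y-x,T)-\frac{x'y'}{\ka T}+4K+2<k-\ell.
\]
Therefore $f\ge\Gamma(y-x,T)-K-\ell$ there.
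\end{proof}

\begin{lm}\label{lm:line}
Fix $\ve>0$. Let $x,y\in[0,N]$ and $\ve N\le T\le N/\ve$. Suppose that $\ve\le|y-x|/(\ka T)\le1-\ve$, or that $x=y=0$. Then w.o.p.\ every solution $h$ on $[0,N]$ has
\begin{equation}\label{eq:line}
h_{s+T}(y)-h_s(x)\ge\Gamma(y-x,T)-N^{0.49}.
\end{equation}
If moreover $y-x=-\ka\te T$ up to rounding, then
\begin{equation}\label{eq:char}
\Ev\bigl|S^\te_{s+T}(y)-S^\te_s(x)-\Gamma(y-x,T)\bigr|\le CN^{0.49}.
\end{equation}
\end{lm}

\begin{proof}
In the first case, move $x$ and $y$ into $[N^{0.4},N-N^{0.4}]$. This changes both sides of \eqref{eq:line} by $O(N^{0.4})$. Cut the line into boundedly many equal pieces of duration at most $N/20$. After a reflection if necessary, Lemma \ref{lm:leg} applies to each piece, with $z$ at distance $N^{0.4}$ to its left. Add the bounds, using that $\Gamma$ is additive along a line.

If $x=y=0$, follow this route. Step to $N^{0.46}$ in no time. Go on to $N^{0.58}$ in time $N^{0.68}$, and then to $N^{0.7}$ in time $N^{0.92}$. Stay there for boundedly many periods of length comparable to $N$ and at most $N/20$, and return by the reversed route. Lemma \ref{lm:leg} applies with $z=0$ to each piece of positive duration. Each piece and each of the two instantaneous steps loses $O(N^{0.48})$ against $-\ka/2$ times its duration.

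Finally, the variable inside the absolute value in \eqref{eq:char} has mean $O(1)$ and polynomially bounded second moment. By \eqref{eq:line} it is at least $-N^{0.49}$ w.o.p. This gives \eqref{eq:char}.
\end{proof}

Next we treat the height at a reservoir. Put $D(\te)=\ka\te(1-\te^2)$.

\begin{lm}\label{lm:res}
Let $w>0$ and $T\le N/10$. There is a variable $Y$, determined by the clocks in $(N/2,N]\times(s,s+T]$ and with law independent of $s$, that has these properties.
\begin{itemize}
\item Every solution $h$ on $[0,N]$ with the true right reservoir has $h_{s+T}(N)-h_s(N)\ge Y$.
\item W.o.p.\ $Y\le R_{s+T}(N)-R_s(N)\le Y+\ell^4$.
\item If $T/N$ is bounded below, then $(Y+v(w)T)/\sqrt T$ converges to a centered normal variable of variance $D(w)$, in law and in its first two moments.
\end{itemize}
If $u>0$, the reflected statement holds for $L$ at the left end.
\end{lm}

\begin{proof}
Let $z=\lceil N/2\rceil$. Let $f$ evolve on $[z,N]$ from the full profile with $f_s(N)=R_s(N)$. It has the true right reservoir, and site $z+1$ is kept occupied. Set $Y=f_{s+T}(N)-f_s(N)$. The first property and the lower bound in the second follow from monotonicity.

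Let $g$ be $S^{w/2}$, shifted so that $g_s(N)=R_s(N)-\ell^3$. Then $(f,g)$ is an ordered pair. Since $0<v(w/2)-v(w)\le w$, the estimate \eqref{eq:conc} gives, w.o.p.\ and throughout $[s,s+T]$,
\[
g(N)\le R(N)-\ell^3/2,\qquad g(z)\ge R(z).
\]
It also gives $g_s(x)\ge R_s(x)$ for $z\le x\le N-C\ell^3$. For larger $x$ we have $R_s(x)\le f_s(x)+c$, where $c=2C\ell^3$. Thus $R_s\le(f_s+c)\vee g_s$.

Suppose $f(N)+c-g(N)$ first drops below $2\ell$ at a time $t\le s+T$. Its jumps are at most $4$, so Corollary \ref{cr:comp} applies to $k=R$ up to and including $t$. The conclusion forces $f_t(N)+c\ge R_t(N)-\ell\ge g_t(N)+2\ell$, a contradiction. Hence the corollary applies up to $s+T$. It gives $f(N)+c\ge R(N)-\ell$, and the second property follows.

For the third, put $y=N-\ka wT$ and write
\[
R_{s+T}(N)-R_s(N)=\bigl[R_{s+T}(N)-R_{s+T}(y)\bigr]+\bigl[R_{s+T}(y)-R_s(N)\bigr].
\]
The first bracket is a sum of $N-y$ independent variables of variance $1-w^2$. The second, once centered, is $O(N^{0.49})$ in $L^1$ by \eqref{eq:char}, and $O(\ell\sqrt N)$ w.o.p.\ by \eqref{eq:conc}. So it is $o(\sqrt N)$ in $L^2$. Exceptional events do not affect the moments, as all heights are bounded by $CN$ plus twice a Poisson count.
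\end{proof}

\section{The cutoff profile}\label{sc:cut}

By reflection it suffices to treat $w>u$. Let $h$ be the open process started from $h_0(x)=-x$. Put
\[
t=T_N+a\sigma\sqrt N,\qquad t_1=\frac N{\ka w},\qquad\Gamma_1=\Gamma(N,t_1)=-wN-v(w)t_1,\qquad\Delta=v(u)-v(w).
\]
Note that $\Delta T_N=2wN$ and $T_N\ge4t_1$. The contributions of the two reservoirs are
\[
A=L_t(0),\qquad B=2\Gamma_1+R_{t-t_1}(N)-R_{t_1}(N).
\]
The second describes a path that crosses the interval in time $t_1$, stays at the right end, and crosses back.

\begin{lm}\label{lm:clt}
$(B-A)/(\sigma\Delta\sqrt N)$ converges in law to a normal variable with mean $a$ and variance one.
\end{lm}

\begin{proof}
The mean of $B-A$ is $-2wN+\Delta t=a\sigma\Delta\sqrt N$. Cut $[t_1,t-t_1]$ and $[0,t]$ into fixed numbers of equal blocks of length at most $N/10$, and apply Lemma \ref{lm:res} to each. The resulting variables use disjoint sets of clocks, so they are independent. If $u=0$, then $A$ is deterministic up to $o_P(\sqrt N)$ by \eqref{eq:char}, and $D(u)=0$. In either case the limit is normal, and the variance before scaling is asymptotic to
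\[
D(w)(T_N-2t_1)+D(u)T_N=\sigma^2\Delta^2N.\qedhere
\]
\end{proof}

Fix $w'\in(w,1)$, and let $\bar h$ be the $(\alpha_{-u},\beta_{-w'})$-process started empty. By monotonicity,
\begin{equation}\label{eq:hbar}
\bar h\le S^{-\te}\quad\text{for all }\te\in[u,w'],\qquad\text{in particular }\bar h\le L.
\end{equation}

\begin{lm}\label{lm:height}
Let $0\le x=x_N\le\sqrt N$. Up to errors $o_P(\sqrt N)$,
\[
h_t(0)\ge A,\qquad B+wx\le h_t(x)\le\max\{A,B+wx\}.
\]
\end{lm}

\begin{proof}
\emph{Lower bounds.} If $u>0$, the first bound follows from Lemma \ref{lm:res}, applied in boundedly many blocks. If $u=0$, it follows from \eqref{eq:line} and \eqref{eq:char} with both points at $0$.

For the second, use \eqref{eq:line} from $0$ at time $0$ to $N$ at time $t_1$. Then use Lemma \ref{lm:res} on $[t_1,t-t_1]$, and \eqref{eq:line} again from $N$ at time $t-t_1$ to $x$ at time $t$. The last piece contributes $\Gamma(N-x,t_1)=\Gamma_1+wx+O(1)$.

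\emph{Upper bound up to time $t_2=3T_N/4$.} Define
\[
c=S^{-w}_{t_1}(N)-R_{t_1}(N)+N^{0.46}.
\]
By \eqref{eq:conc}, w.o.p.\ $c=-2wN+O(\ell\sqrt N)$. We apply Corollary \ref{cr:comp} to $k=h$ and the ordered pair $(R+c,\bar h)$. The initial condition holds since $h_0=\bar h_0$. The boundary rates are related as required, so only the two gaps of size $\ell$ need checking.

At the right end we need $\bar h_s(N)-R_s(N)\le c-\ell$ for $s\le t_2$. For $|s-t_1|\le N^{0.9}$ this follows from \eqref{eq:hbar} with $\te=w$ and from \eqref{eq:conc}, because $S^{-w}_s(N)-R_s(N)$ has no drift. For $\pm(s-t_1)>N^{0.9}$ take $\te=w\mp\xi$ with $\xi=N^{-0.15}$. Then
\[
\Ev\bigl[S^{-\te}_s(N)-R_s(N)\bigr]=-2wN-\ka w\xi|s-t_1|+\tfrac\ka2\xi^2s\le-2wN-N^{0.7},
\]
and \eqref{eq:conc} gives the claim again.

At the left end, the argument for the first lower bound applies to $\bar h$ as well. Use it on a time grid of mesh $\ve N$, and bound the motion between grid points by the number of boundary rings. W.o.p.\ this gives $\bar h_s(0)\ge-v(u)s-C\ve N$ for all $s\le t_2$. Hence
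\[
\bar h_s(0)-R_s(0)-c\ge2wN-\Delta t_2-C\ve N=wN/2-C\ve N,
\]
which exceeds $\ell$ if $\ve$ is small. We conclude, using \eqref{eq:hbar}, that w.o.p.
\begin{equation}\label{eq:t2}
h_{t_2}\le\bigl((R_{t_2}+c)\vee L_{t_2}\bigr)+\ell.
\end{equation}

\emph{Upper bound up to time $t$.} Restart at $t_2$ with the ordered pair $(R+c+\ell,L+c')$, where
\[
c'=3\ell+\sup_{t_2\le s\le t}\bigl(R_s(0)+c-L_s(0)\bigr)^+.
\]
The initial condition is \eqref{eq:t2}, and the gap at the left end holds by the choice of $c'$. Put $B'=R_t(0)+c$. The process $R_s(0)-L_s(0)$ has drift $\Delta>0$, so \eqref{eq:conc} gives
\[
c'\le(B'-A)^++C\ell^2=O(\ell\sqrt N).
\]
At the right end, for $s\ge t_2$,
\[
R_s(N)+c-L_s(N)\ge(u-w)N+\Delta t_2-C\ell\sqrt N\ge wN/3,
\]
so the gap holds there too. Corollary \ref{cr:comp} and \eqref{eq:conc} now give
\[
h_t(x)\le\max\{B'+wx,\ A-ux+c'\}+o(\sqrt N)\le\max\{A,B'+wx\}+o(\sqrt N).
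\]
Finally, \eqref{eq:char} shows that $S^{-w}_{t_1}(N)$ and $R_t(0)-R_{t-t_1}(N)$ both equal $\Gamma_1+o_P(\sqrt N)$. Hence $B'=B+o_P(\sqrt N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:cut}]
Apply Proposition \ref{pr:merge} with $g=\bar h$. By Lemma \ref{lm:height} and \eqref{eq:hbar}, $h_t(0)-\bar h_t(0)\ge B-A-o_P(\sqrt N)$. Lemma \ref{lm:clt} and \eqref{eq:PN} give
\begin{equation}\label{eq:ub}
\limsup_Nd_N(t)\le\limsup_NP_N(t)\le1-\Phi(a).
\end{equation}

For the lower bound fix $\ve\in(0,1)$ and put $x=\lfloor\ve\sqrt N\rfloor$. Let $E$ be the set of configurations with $h(x)-h(0)\le wx/2$. By Lemma \ref{lm:height}, outside an event of vanishing probability, $h_t\notin E$ when $B\ge A$, and $h_t\in E$ when $A-B\ge\ve\sqrt N$.

The first fact and \eqref{eq:ub} give $\limsup_N\mu_N(E)\le2(1-\Phi(a))$. This holds for every $a$, so $\mu_N(E)\to0$. The second fact then gives
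\[
\liminf_Nd_N(t)\ge\lim_N\Pv\{A-B\ge\ve\sqrt N\}=1-\Phi\Bigl(a+\frac\ve{\sigma\Delta}\Bigr).
\]
Let $\ve\to0$.
\end{proof}

\section{The coexistence line}\label{sc:co}

Now $u=w>0$, so $L$ has the true left reservoir and $R$ the true right one. The shock is driven by
\[
W_t=R_t(0)-L_t(0).
\]
By \eqref{eq:conc}, w.o.p.\ $R_t(N)-L_t(N)=W_t+2wN+O(\ell\sqrt N)$ for all $t\le N^3$.

We first note that $R$ and $L$ forget their past quickly. Apply Proposition \ref{pr:merge} to the rates $(\alpha_w,\beta_w)$ of $R$, with $(\alpha',\beta')=(\alpha_0,\beta_0)$. There $h\ge R-2N$ and $g\le S^0$. By \eqref{eq:conc}, w.o.p.\ $R(0)-S^0(0)\ge3N$ at time $C_1N$, if $C_1$ is large. With the reflected argument for $L$, this shows:
\begin{equation}\label{eq:forget}
\parbox{0.82\textwidth}{under the dynamics of $R$, and under that of $L$, w.o.p.\ all initial configurations merge within time $C_1N$.}
\end{equation}

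\begin{lm}\label{lm:bm}
The process $(W_{tN^2}/N)_{t\ge0}$ converges weakly, uniformly on compact sets, to a Brownian motion $\Bc$ with variance $2D(w)$ per unit time.
\end{lm}

\begin{proof}
Cut time into blocks of length $T=N/10$. By Lemma \ref{lm:res}, the increment of $R(N)$ over block $j$ is $Y_j+E_j$. Here the $Y_j$ are i.i.d., and w.o.p.\ $0\le E_j\le\ell^4$.

For all but the first $O(1)$ blocks, recompute $E_j$ from the process started empty a time $C_1N$ before the block, and truncate the result to $[0,\ell^4]$. By \eqref{eq:forget} the new variable $E_j'$ equals $E_j$ w.o.p. The $E_j'$ have a bounded range of dependence. Hoeffding's inequality shows that w.o.p.\ their centered partial sums over $O(N)$ blocks are $O(\ell^5\sqrt N)$. Also $\Ev Y_j+\Ev E_j'=-v(w)T+O(N^{-2})$. Using \eqref{eq:conc} inside blocks, we obtain
\[
R_s(0)+v(w)s=\sum_{j\le s/T}(Y_j-\Ev Y_j)+o(N)
\]
w.o.p., uniformly for $s$ up to any fixed multiple of $N^2$. The $Y_j$ have variance $(1+o(1))D(w)T$. They satisfy Lindeberg's condition, being within $C\ell\sqrt N$ of their mean w.o.p. The same holds for $L(0)$, with summands independent of the $Y_j$. Donsker's theorem for triangular arrays completes the proof.
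\end{proof}

The probability that $\Bc$ stays in an interval of length $2w$ around its starting point decays at the exponential rate $\pi^2D(w)/(2w)^2=\lambda$.

\begin{proof}[Proof of Theorem \ref{tm:gap}]
\emph{Lower bound on the gap.} Fix $t$. We show that w.o.p.\ all initial states have merged by time $tN^2$ if there are integers $s<s'\le tN^2$ with
\begin{equation}\label{eq:rise}
W_{s'}-W_s\ge2wN+N^{0.9}.
\end{equation}
By a union bound we may fix $s$ and $s'$. By \eqref{eq:conc} we may assume $s'-s\ge t_1=N/(\ka w)$.

At time $s$, start the open process $h$ and the $(\alpha,\beta_{-w})$-process $g$ from the profile $-x$. By \eqref{eq:line} and \eqref{eq:conc}, at time $s+t_1$ and at the site $N$ we have
\[
h\ge R-R_s(0)-2wN-N^{0.6}.
\]
Since $R$ is denser than $h$, this holds at all sites. It persists in time, because $R$ has the larger entry rate and the same exit rate. On the other hand $g\le L-L_s(0)$. So \eqref{eq:rise} implies $h_{s'}(0)-g_{s'}(0)\ge N^{0.9}/2$, and Proposition \ref{pr:merge} gives the claim.

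By reflection, a fall of $W$ by $2wN+2N^{0.9}$ has the same effect. Lemma \ref{lm:bm} now yields
\[
\limsup_NP_N(tN^2)\le\Pv\Bigl\{\max_{[0,t]}\Bc-\min_{[0,t]}\Bc\le2w\Bigr\}\le e^{-\lambda t+o(t)}.
\]
For the last inequality, note that for any $\ve>0$ such a path stays in one of finitely many fixed intervals of length $2w+\ve$. By \eqref{eq:gap} and \eqref{eq:PN}, $N^2\gap\ge-t^{-1}\log P_N(tN^2)$. Letting $N\to\infty$ and then $t\to\infty$ gives $\liminf_NN^2\gap\ge\lambda$.

\emph{Upper bound on the gap.} Here time must tend to infinity with $N$ fixed. Fix a small $\ve>0$ and $t\ge1$, and cut time into periods of length $tN^2$. Call a state of $(R,L)$ \emph{central} if $|W|\le\ve N$ and, for all $x$,
\[
|R(x)-R(0)-wx|\le N^{0.6},\qquad|L(x)-L(0)+wx|\le N^{0.6}.
\]
Call a period \emph{good} if it contains at most $N^4$ rings in $[0,N]$, if it ends in a central state, and if throughout it
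\begin{equation}\label{eq:good}
|W|\le(w-\ve)N,\qquad|R(N)-L(N)-W-2wN|\le\ve N/2.
\end{equation}

From a central state, couple $R$ and $L$ with stationary copies that have the same heights at $0$. W.o.p.\ they stay within $2N^{0.6}$ of these copies, and by \eqref{eq:forget} they end the period with the same configurations. By Lemma \ref{lm:bm} and \eqref{eq:conc}, for large $N$ the period is good with probability at least
\[
\tfrac12\inf_{|y|\le\ve}\Pv\bigl\{|y+\Bc|<w-2\ve\text{ on }[0,t],\ |y+\Bc_t|<\ve/2\bigr\}\ge c_\ve e^{-\lambda_\ve t}.
\]
Here $c_\ve>0$ does not depend on $t$, and $\lambda_\ve\to\lambda$ as $\ve\to0$. The initial state is central w.o.p. By the Markov property, the first $n$ periods are all good with probability at least $\frac12(c_\ve e^{-\lambda_\ve t})^n$.

Let $c$ be an even integer within $2$ of $-wN$. For $i=0,1$, let $F^i$ and $m^i$ come from Proposition \ref{pr:mc} for the pair $(R+c+2i,L)$. Both pairs have the same hidden rings and the same $\Gc$. Consider the events that $F^i(j)=j^+$ after a given ring, for $j=\pm(\ell-2)$. Given $\Gc$, they are decreasing in the hidden marks. By Harris's inequality and \eqref{eq:geom}, given $n$ good periods they all hold with conditional probability at least
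\[
(1-C\tau^{-\ell/2})^{4nN^4}\ge2^{-n}
\]
for large $N$. (For $q=0$ they always hold.)

On the intersection of all these events, \eqref{eq:m} and \eqref{eq:good} show that $m^i=L$ at the sites $0,1$, and $m^i=R+c+2i$ at the sites $N-1,N$. Thus $m^i$ obeys both true boundary rules, and coincides with the open process $h^i$ started from $(R_0+c+2i)\vee L_0$. In particular, at time $ntN^2$ the configuration of $h^1$ has one more particle than that of $h^0$.

The process $h^1$ is always denser than $h^0$. So the probability of this intersection is at most the difference of their mean particle numbers, which is at most $2Nd_N(ntN^2)$. We have shown that for large $N$ and all $n$,
\[
d_N(ntN^2)\ge\frac1{4N}\Bigl(\frac{c_\ve}2e^{-\lambda_\ve t}\Bigr)^n.
\]
By \eqref{eq:gap}, $N^2\gap\le\lambda_\ve+t^{-1}\log(2/c_\ve)$. Let $N\to\infty$, then $t\to\infty$, and finally $\ve\to0$.
\end{proof}

\appendix
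\section{Concentration of the stationary solutions}

We prove \eqref{eq:conc}, writing $S=S^\te$. The drift of $S(x)$ at an interior site is
\[
b_x=-2p\,\eta_x(1-\eta_{x+1})+2q\,\eta_{x+1}(1-\eta_x).
\]
Under the Bernoulli law these variables are bounded and $1$-dependent, with mean $-v(\te)$. The configuration just before any ring has this law. Apply Hoeffding's inequality and take a union bound over the rings up to time $N^3$. W.o.p., at all these times and on every interval of $n$ sites, the sum of the $2\eta_x-1$ and the sum of the $b_x$ are within $\ell\sqrt n$ of their means. This gives \eqref{eq:conc} for $s=t$.

It remains to treat $x=y$ and $T=t-s\le CN$ with $T>0$. Let $n=\min\{\lceil T\rceil,\lfloor N/2\rfloor\}$. Let $\bar S$ be the average of $S$ over $n$ consecutive interior sites within distance $n$ of $x$. By the equal time estimate, $\bar S_t-\bar S_s$ is within $C\ell\sqrt n$ of $S_t(x)-S_s(x)$. The integrated drift of $\bar S$ is within $T\ell/\sqrt n\le C\ell\sqrt{1+T}$ of $-v(\te)T$.

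The martingale part of $\bar S$ has jumps of size $2/n$, at total rate at most $n$. By the exponential martingale inequality, w.o.p.\ its oscillation over any time interval of length $Cn$ with integer starting point is at most $\ell$. A union bound over starting points and blocks of sites finishes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ACG} A.~Aggarwal, I.~Corwin, and P.~Ghosal. The ASEP speed process. \emph{Adv. Math.}, 422:109004, 2023.

\bibitem{ACH} A.~Aggarwal, I.~Corwin, and M.~Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. Preprint, 2024.

\bibitem{BKS} M.~Bal\'azs, J.~Komj\'athy, and T.~Sepp\"al\"ainen. Fluctuation bounds in the exponential bricklayers process. \emph{J. Stat. Phys.}, 147:35--62, 2012.

\bibitem{BKS1} M.~Bal\'azs, J.~Komj\'athy, and T.~Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 48:151--187, 2012.

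\bibitem{BS} M.~Bal\'azs and T.~Sepp\"al\"ainen. Fluctuation bounds for the asymmetric simple exclusion process. \emph{ALEA}, 6:1--24, 2009.

\bibitem{BN} A.~Bufetov and P.~Nejjar. Cutoff profile of ASEP on a segment. \emph{Probab. Theory Related Fields}, 183, 2022.

\bibitem{ES} D.~Elboim and D.~Schmid. Mixing times and cutoff for the TASEP in the high and low density phase. \emph{Probab. Math. Phys.}, 5, 2024.

\bibitem{FF} P.~A. Ferrari and L.~R.~G. Fontes. Current fluctuations for the asymmetric simple exclusion process. \emph{Ann. Probab.}, 22:820--832, 1994.

\bibitem{FKS} P.~A. Ferrari, C.~Kipnis, and E.~Saada. Microscopic structure of travelling waves in the asymmetric simple exclusion process. \emph{Ann. Probab.}, 19:226--244, 1991.

\bibitem{FS} P.~L. Ferrari and D.~Schmid. Mixing times for the open ASEP at the triple point. Preprint, 2025.

\bibitem{GNS} N.~Gantert, E.~Nestoridi, and D.~Schmid. Mixing times for the simple exclusion process with open boundaries. \emph{Ann. Appl. Probab.}, 33, 2023.

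\bibitem{Ga} J.~G\"artner. Convergence towards Burgers' equation and propagation of chaos for weakly asymmetric exclusion processes. \emph{Stochastic Process. Appl.}, 27:233--260, 1988.

\bibitem{dGE} J.~de Gier and F.~H.~L. Essler. Slowest relaxation mode of the partially asymmetric exclusion process with open boundaries. \emph{J. Phys. A}, 41:485002, 2008.

\bibitem{HS} J.~He and D.~Schmid. Limit profile for the ASEP with one open boundary. Preprint, 2023.

\bibitem{KSKS} A.~B. Kolomeisky, G.~M. Sch\"utz, E.~B. Kolomeisky, and J.~P. Straley. Phase diagram of one-dimensional driven lattice gases with open boundaries. \emph{J. Phys. A}, 31:6911--6919, 1998.

\bibitem{LL} C.~Labb\'e and H.~Lacoin. Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling. \emph{Ann. Probab.}, 47:1541--1586, 2019.

\bibitem{Sch} D.~Schmid. Mixing times for the TASEP in the maximal current phase. \emph{Ann. Probab.}, 51, 2023.

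\bibitem{SY} D.~Schmid and Z.~Yang. Sharp approximations for the stationary measures of the open ASEP II: The coexistence line. arXiv:2610.37636, 2026.

\end{thebibliography}
\end{document}
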